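\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\mathbf v}
\newcommand{\uu}{\mathbf u}
\newcommand{\ww}{\mathbf w}
\newcommand{\nn}{\mathbf n}
\newcommand{\ta}{\mathbf t}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathbf m}
\newcommand{\cc}{\mathbf c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Multi-Phase Flows with Triple Junctions]{Well-Posedness and Stability of Multi-Phase Navier--Stokes Flows with Triple Junctions}
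\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multi-phase flow, triple junction, surface tension, free boundary problem, maximal regularity, convergence to equilibrium}
\subjclass[2020]{35R35, 35Q30, 35B40, 76D03, 76D45}

\begin{abstract}
We study $N$ immiscible, incompressible viscous fluids in a bounded planar domain, separated by interfaces which carry surface tension and meet in moving triple junctions. This free boundary problem is the formal sharp interface limit of the multi-component Navier--Stokes/Cahn--Hilliard system. For arbitrary densities and viscosities, and all surface tensions satisfying the strict triangle inequalities, we prove local existence, uniqueness and continuous dependence on the data. The data may be large, and the initial interfaces need only be of class $H^s$ for some $s>3/2$. Near a strictly stable equilibrium with the same enclosed areas, solutions are global and converge exponentially to a congruent equilibrium.
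\end{abstract}
\maketitle

\section{Introduction}

This paper concerns $N$ immiscible, incompressible Newtonian fluids in a bounded domain $\Omega\subset\R^2$. They are separated by a network $\Gamma(t)$ of curves meeting in triple junctions, and their motion is governed by
\begin{alignat}{2}
\rho(\partial_t\vv+(\vv\cdot\nabla)\vv)-\dv(2\nu D\vv)+\nabla\pi=0,\quad \dv\vv&=0&&\quad\text{in }\Omega\setminus\Gamma(t),\label{eq1}\\
[\vv]=0,\quad -[2\nu D\vv-\pi I]\nn&=\sigma\kappa\nn&&\quad\text{on }\Gamma(t),\label{eq2}\\
V_\Gamma&=\vv\cdot\nn&&\quad\text{on }\Gamma(t),\label{eq3}\\
\sigma_1\ta_1+\sigma_2\ta_2+\sigma_3\ta_3&=0&&\quad\text{at each junction},\label{eq4}
\end{alignat}
subject to
\begin{equation}\label{eq5}
\vv|_{\partial\Omega}=0,\qquad \vv|_{t=0}=\vv_0,\qquad\Gamma(0)=\Gamma_0 .
\end{equation}
Here $\vv$ is the velocity, $D\vv$ its symmetric gradient and $\pi$ the pressure. The density $\rho$ and the viscosity $\nu$ are constant in each fluid, and the surface tension $\sigma$ is constant on each curve. By $\ta$, $\nn$, $\kappa$ and $V_\Gamma$ we denote the unit tangent, unit normal, curvature and normal velocity, and by $[\,\cdot\,]$ the jump in the direction of $\nn$. In Neumann's law \eqref{eq4}, which fixes the three angles, the tangents point away from the junction.

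Problem \eqref{eq1}--\eqref{eq5} is what the multi-component Navier--Stokes/Cahn--Hilliard system of Dong \cite{Dong} is designed to approximate. Abels, Garcke and Poiatti \cite{AGP} constructed weak and strong solutions of that system and proved their convergence to equilibrium. They point out that its limit for vanishing interface width and bulk mobility was derived formally by Dunbar, Lam and Stinner \cite{DLS}, and that \eqref{eq4} is what distinguishes this limit from the two-phase case. The formal derivation, like the numerical method of \cite{GNZ}, presupposes that the limit problem determines an evolution.

Without junctions this is well understood. Local well-posedness is due to Denisova and Solonnikov \cite{DS} and to Pr\"uss and Simonett \cite{PS}, and stability of equilibria to K\"ohne, Pr\"uss and Wilke \cite{KPW}. Planar Stokes flows with $H^s$-interfaces, $s>3/2$, were treated by Matioc and Prokert \cite{MP}. For varifold solutions and weak--strong uniqueness see \cite{Abels,FH}, and for two-phase sharp interface limits see \cite{AL,AFLM}. Interfaces ending on a wall with slip were studied by Wilke \cite{Wilke} for a right contact angle, and by Guo and Tice \cite{GT} for one fluid near equilibrium with a dynamic contact law. Triple junctions have been handled for purely geometric evolutions, see \cite{BR,DGK,AAG}.

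We know of no well-posedness result for viscous flows with triple junctions, even with equal material constants or without inertia. We prove such a result in the plane, for all material constants, together with the asymptotic stability of strictly stable equilibria. The obstacle is that the velocity cannot be expected to be Lipschitz continuous at a junction, nor the curvature to be bounded (Section \ref{sec:sing}). This speaks against Lagrangian coordinates and against the function spaces of the two-phase theory. The energy method, on the other hand, controls $\vv$ in $H^1$ and $\Gamma$ in $H^{3/2}$, which just fails to make the velocity and the tangents continuous.

We do not compute corner singularities. Instead we observe that the spaces of height functions without the angle condition ($s<3/2$) and with it ($s>3/2$) form a single interpolation scale. At $s=3/2$ the linearized problem can be inverted by the energy method, uniformly in the resolvent parameter. A theorem of \v{S}ne\u{\i}berg \cite{Sn} then carries invertibility to some $s>3/2$, and this suffices for the nonlinear problem. The use of that theorem for small gains of regularity is known, see \cite{ABES}. Our height functions are a variant of those in \cite{DGK}, and the stability proof follows the idea of the generalized principle of linearized stability \cite{PSZ}.

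Section \ref{sec:frame} fixes notation and assumptions. Section \ref{sec:prel} contains the geometric tools and the notion of solution, and Section \ref{sec:main} the main results. The linear theory is developed in Section \ref{sec:lin}. The two main theorems are proved in Sections \ref{sec:wp} and \ref{sec:stab}.

\section{The mathematical framework}\label{sec:frame}

Let $\Omega\subset\R^2$ be a bounded smooth domain. We write $\|\cdot\|$ for $L^2$-norms and $\xi^\perp$ for the rotation of $\xi$ by a positive right angle. Along a curve, $\nn=\ta^\perp$ and $\partial_s\ta=\kappa\nn$. With the Stokes operator $\mathbb A$ we set $V^r=D(\mathbb A^{r/2})$ and $V^{-r}=(V^r)'$ for $r\ge0$. If $\frac12<r\le2$, then $V^r$ consists of the solenoidal fields in $H^r(\Omega)$ with zero trace. Fields in $L^2(\Omega)$ act on $V^r$ through the scalar product.

Let $\cG$ be a finite graph whose edges are compact intervals or circles, with three ends of edges meeting at each vertex. The spaces $H^r(\cG)$ and $C^1(\cG)$ are defined edge by edge, without conditions at the vertices. For $\delta\in(0,\frac14]$, a \emph{network of class $\delta$} is a continuous injective map $\gamma\colon\cG\to\Omega$ such that $\gamma\in H^{3/2+\delta}(\cG)$, $\gamma'\neq0$ on each closed edge, and \eqref{eq4} holds. The components of $\Omega\setminus\gamma(\cG)$ are its \emph{cells}. A \emph{state of class $\delta$} is a pair $(\vv,\gamma)$ consisting of $\vv\in V^{1+\delta}$ and such a network. Throughout we assume:
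\begin{itemize}
\item[(\textbf{A1})] Each edge carries a constant $\sigma>0$. At each vertex the three constants satisfy the strict triangle inequalities.
\item[(\textbf{A2})] Each edge separates two different cells. Each cell carries constants $\rho,\nu>0$, which it keeps when the network moves.
\end{itemize}
The angles at a junction then lie strictly between $0$ and $180$ degrees, and the cells are Lipschitz domains.

We use the following standard facts on bounded Lipschitz domains in $\R^n$, $n=1,2$. For $0\le r<\frac12$ we have $H^{-r}=(H^r)'$, and indicator functions of Lipschitz subdomains are multipliers on $H^{\pm r}$. Moreover,
\begin{align}
\|fg\|_{H^r}&\le C\|f\|_{H^{r_1}}\|g\|_{H^r}&&\text{if }r_1>\tfrac n2,\ -\tfrac12<r\le r_1,\label{prod}\\
\|fg\|_{H^r}&\le C(\|f\|_{L^\infty}\|g\|_{H^r}+\|f\|_{H^r}\|g\|_{L^\infty})&&\text{if }r\ge0.\label{tame}
\end{align}
For $r>\frac n2$ and smooth $\Psi$, the map $f\mapsto\Psi(f)$ is smooth on $H^r$, and $\|\Psi(f)\|_{H^r}\le C(\|f\|_{L^\infty})(1+\|f\|_{H^r})$. Composition with a $C^1$-diffeomorphism of class $H^{r_1}$, $r_1>\frac n2+1$, or with its inverse preserves $H^r$ for $0\le r\le r_1$, see \cite{IKT}. For $0\le r\le1$ a bi-Lipschitz map is enough.

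\section{Preliminaries}\label{sec:prel}

Fix a network $\gamma_0$ of class $\delta_0$, parametrized by arclength $s$, and identify $\cG$ with $\Sigma=\gamma_0(\cG)$. Unless stated otherwise, $\ta$ and $\nn$ refer to $\Sigma$, and $\rho_0,\nu_0$ are the corresponding piecewise constant coefficients. The scalar product of $L^2(\Sigma)$, and the dualities $\langle\cdot,\cdot\rangle$ extending it, include the weight $\sigma$. Normal components, such as the functions $h$ below, change sign when an edge is reversed. In conditions at a vertex $Q$ the three edges $i=1,2,3$ are always oriented away from $Q$.

\subsection{Function spaces on the network}
Let
\[
Y^1=\Big\{h\in H^1(\Sigma):\ \sum_i\sigma_ih_i(Q)=0\ \ \forall Q\Big\},\qquad
Z^1=\{g\in H^1(\Sigma):\ g_1(Q)=g_2(Q)=g_3(Q)\ \ \forall Q\}.
\]
The closed operator $d=\partial_s$ in $L^2(\Sigma)$ with domain $Y^1$ has the adjoint $d^*=-\partial_s$ with domain $Z^1$. Put $\Lambda=(1+d^*d)^{1/2}$, and let $Y^r$ and $Z^r$, $r\in\R$, be the Hilbert scales generated by $\Lambda$ and by $(1+dd^*)^{1/2}$. By polar decomposition, $d\colon Y^r\to Z^{r-1}$ and $d^*\colon Z^r\to Y^{r-1}$ are Fredholm operators for all $r$, with opposite indices independent of $r$.

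Near a vertex we can write uniquely
\begin{equation}\label{split}
h_i(s)=\alpha(s)+\cc(s)\cdot\nn_i(Q),\qquad \alpha(s)\in\R,\quad\cc(s)\in\R^2,
\end{equation}
because the triples $(\cc\cdot\nn_i(Q))_i$ fill the plane $\sum_i\sigma_ih_i=0$. The operator $d^*d$ imposes a Dirichlet condition on $\alpha$ and a Neumann condition on $\cc$. For $dd^*$ the two are exchanged. Localization and interpolation on the half-line \cite{LM} therefore give the following description, with equivalent norms.
\begin{itemize}
\item For $|r|<\frac12$ we have $Y^r=Z^r=H^r(\Sigma)$.
\item The space $Y^{1/2}$ consists of the $h\in H^{1/2}(\Sigma)$ with $\int|\alpha|^2s^{-1}ds<\infty$ at each vertex.
\item For $\frac12<r<\frac32$, $Y^r$ and $Z^r$ are the subspaces of $H^r(\Sigma)$ given by the vertex conditions of $Y^1$ and $Z^1$.
\item For $\frac32<r\le2$ we have $Y^r=\{h\in Y^1:h'\in Z^{r-1}\}$.
\end{itemize}

On each edge choose a smooth unit vector field $\ee$ with $a:=\ee\cdot\ta\ge\frac12$, which equals the constant $\ta_i(Q)$ near each endpoint $Q$. Put $\mm=\ee^\perp$. Let $\chi_Q$ be smooth cutoff functions on $\Sigma$ with disjoint supports, equal to $1$ near $Q$ and supported where $\ee=\ta_i(Q)$. We call $\eta\in L^2(\Sigma)$ \emph{flux-free} if $\eta\nn$, extended by zero to $\partial\Omega$, has zero flux through the boundary of each cell.

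\begin{lemma}\label{lem:trace}
The map $\uu\mapsto\uu\cdot\nn$ is bounded from $V^{1+\theta}$ to $Y^{1/2+\theta}$ for $|\theta|\le\delta_0$. The image of $V^1$ is the space of flux-free elements of $Y^{1/2}$.
\end{lemma}

\begin{proof}
For $\theta=\pm\delta_0$ boundedness follows from the trace theorem, \eqref{prod} and $\sum_i\sigma_i\nn_i(Q)=0$. The other values follow by interpolation. Normal traces of solenoidal fields are flux-free.

Conversely, let $\eta\in Y^{1/2}$ be flux-free. Decompose it by \eqref{split} at each vertex and set $\mathbf U=\eta\nn+\sum_Q\chi_Q(\cc\cdot\ta)\ta\in H^{1/2}(\Sigma)$. Near $Q$ we have
\[
\mathbf U_i-\cc=\big(\alpha+\cc\cdot(\nn_i(Q)-\nn)\big)\nn,\qquad|\nn_i(Q)-\nn|\le Cs^{\delta_0}.
\]
Since $\cc$ lies in $L^q$ for all finite $q$, it follows that $\int|\mathbf U_i-\cc|^2s^{-1}ds<\infty$. For $i\ne j$ we obtain
\[
\iint\frac{|\mathbf U_i(s)-\mathbf U_j(s')|^2}{(s+s')^2}\,ds\,ds'\le C\|\cc\|_{H^{1/2}}^2+C\sum_l\int|\mathbf U_l-\cc|^2\frac{ds}s<\infty .
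\]
The distance between the two points involved is comparable to $s+s'$. Thus $\mathbf U$, extended by zero to $\partial\Omega$, is in $H^{1/2}$ on the boundary of each cell and has zero flux. It has a solenoidal $H^1$-extension to each cell \cite{Galdi}, and these extensions together form an element of $V^1$.
\end{proof}

\subsection{Height functions}
For $h\in Y^r$, $r>\frac12$, let $\cc_Q(h)\in\R^2$ be the vector with $\cc_Q(h)\cdot\nn_i(Q)=h_i(Q)$ for all $i$. Define
\[
\zeta(h)=h\mm+\sum_Q\chi_Q\,(\cc_Q(h)\cdot\ee)\,\ee,\qquad\gamma_h=\gamma_0+\zeta(h).
\]
Then $\zeta(h)$ is continuous on $\Sigma$, with value $\cc_Q(h)$ at $Q$. Moreover,
\begin{equation}\label{gprime}
\gamma_h'=\ta+h'\mm+\mathbf r(h),
\end{equation}
where $\mathbf r\colon Y^r\to H^r(\Sigma)$ is bounded and linear, and $\mathbf r(h)$ vanishes near the vertices. In particular $\gamma_h'=\ta_i+h_i'\nn_i$ at $Q$. So for $h$ small in $C^1$, Neumann's law holds for $\gamma_h$ if and only if $h_1'=h_2'=h_3'$ at each vertex. This is the linear condition contained in $Y^r$ for $r>\frac32$.

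\begin{lemma}\label{lem:ext}
There is a linear operator $\cE$, bounded from $Y^r$ to $H^{r+1/2}(\Omega)^2$ for all $r\in(\frac12,\frac32+\delta_0]\setminus\{\frac32\}$, such that $\cE h=\zeta(h)$ on $\Sigma$ and $\cE h$ is supported in a fixed compact subset of $\Omega$.
\end{lemma}

\begin{proof}
Take $\varrho\in C_c^\infty(1,2)$ with $\int\varrho\,dy=1$ and $\int y\varrho\,dy=0$, a cutoff $\chi$ equal to $1$ near $0$, and $L>0$. The usual lifting
\[
Sf(x_1,x_2)=\chi(x_2)\int f(x_1-L|x_2|y)\varrho(y)\,dy
\]
maps $H^r(\R)$ to $H^{r+1/2}(\R^2)$ for $0<r<2$. On $\{x_2=0\}$ it has trace $f$ and, if $r>1$, vanishing normal derivative. If $f=0$ on $(-\infty,0)$, then $Sf$ is supported in the cone $\{x_1\ge L|x_2|\}$.

Consider first the three rays with directions $\ta_i=\ta_i(Q)$. Let $f_i\in H^r(0,\infty)$ have a common value at $0$, and let $\sum_i\sigma_if_i'(0)=0$ if $r>\frac32$. After subtracting a multiple of $\chi(|x|)$, the common value is zero. Write $f_i=\alpha+\cc\cdot\ta_i$ as in \eqref{split}. Then $\cc(0)=0$, so the odd extension of $\cc=(c_1,c_2)$ lies in $H^r(\R)$. The function $U(x)=Sc_1(x_1,x_2)+Sc_2(x_2,x_1)$ vanishes at $0$. If $r>\frac32$, then also $\nabla U(0)\cdot\ta_i=\cc'(0)\cdot\ta_i=f_i'(0)$. Hence $f_i(s)-U(s\ta_i)$, extended by zero, lies in $H^r(\R)$. We lift it by $S$ in coordinates adapted to the $i$-th ray, with $L$ so large that the cone misses the other rays. Adding the three liftings to $U$ gives an extension of $(f_i)$, by a formula independent of $r$.

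By \eqref{eq4} this applies to the components of $\gamma_0$, cut off away from $Q$. It gives $\Theta\in H^{2+\delta_0}$ with $\Theta(s\ta_i)=\gamma_{0,i}(s)$ for small $s$ and $\nabla\Theta(0)=I$. So $\Theta$ is a local diffeomorphism which straightens $\Sigma$. At an interior point $s_0$ of an edge, $S\gamma_0+x_2\nn(s_0)$ does the same. The components of $\zeta(h)$ satisfy the conditions on $(f_i)$, since $\zeta(h)_i'(Q)=h'(Q)\nn_i(Q)$ when $r>\frac32$. We extend them in each chart and use a smooth partition of unity.
\end{proof}

\begin{lemma}\label{lem:rep}
Every network $\gamma$ of class $\delta_0$ which is sufficiently close to $\gamma_0$ in $C^1$ is a reparametrization of some $\gamma_h$ with $h\in Y^{3/2+\delta_0}$. The norm of $h$ is bounded in terms of $\|\gamma\|_{H^{3/2+\delta_0}}$, and $h\to0$ in $C^1$ as $\gamma\to\gamma_0$ in $C^1$. If a family of such networks lies in $L^\infty(0,T;H^{3/2+\delta_0})\cap W^{1,\infty}(0,T;H^{1/2+\delta_0})$, then so does $h$.
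\end{lemma}

\begin{proof}
Put $\ell=\sum_Q\chi_Q(\gamma(Q)-\gamma_0(Q))\cdot\ee$, and extend each edge of $\gamma$ affinely beyond its ends. For $\varsigma$ near $s$ we have $\gamma'(\varsigma)\cdot\ee(s)\ge\frac14$. Hence the equation $(\gamma(\varsigma)-\gamma_0(s))\cdot\ee(s)=\ell(s)$ has a unique solution $\varsigma(s)$ near $s$. It fixes the endpoints, and
\[
\varsigma'=\frac{a+\ell'-(\gamma\circ\varsigma-\gamma_0)\cdot\ee'}{(\gamma'\circ\varsigma)\cdot\ee},\qquad
\partial_t\varsigma=\frac{\partial_t\ell-(\partial_t\gamma\circ\varsigma)\cdot\ee}{(\gamma'\circ\varsigma)\cdot\ee}.
\]
Thus $\varsigma$ is $C^1$-close to the identity. As $\frac12+\delta_0<1$, both right-hand sides are bounded in $H^{1/2+\delta_0}$. The function $h=(\gamma\circ\varsigma-\gamma_0)\cdot\mm$ satisfies $\gamma\circ\varsigma=\gamma_h$ and has the stated bounds. The vertex condition on $h'$ follows from \eqref{eq4}.
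\end{proof}

\subsection{Solutions and equilibria}

\begin{definition}[Solution]\label{def:sol}
A solution of class $\delta$ on $[0,T]$ is a family of states $(\vv(t),\gamma(t))$ with
\[
\vv\in L^\infty(0,T;V^{1+\delta})\cap C([0,T];V^0),\qquad
\gamma\in L^\infty(0,T;H^{3/2+\delta}(\cG))\cap W^{1,\infty}(0,T;H^{1/2+\delta}(\cG)),
\]
such that $(\partial_t\gamma-\vv\circ\gamma)\cdot\gamma'^\perp=0$ and
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Omega\Big(2\nu D\vv:D\phi-\rho\vv\cdot(\partial_t\phi+(\vv\cdot\nabla)\phi)\Big)dx\,dt+\int_0^T\!\!\int_{\Gamma(t)}\sigma\,\ta_{\Gamma(t)}\cdot\partial_s\phi\,ds\,dt=0
\end{equation}
for all solenoidal $\phi\in C_c^\infty(\Omega\times(0,T))^2$, where $\Gamma(t)=\gamma(t)(\cG)$. We identify solutions, and states, which differ only in the parametrization.
\end{definition}

Identity \eqref{weak} is the usual weak form of \eqref{eq1}--\eqref{eq2}. The velocity and the tangents of a solution are H\"older continuous, so \eqref{eq3} and \eqref{eq4} hold pointwise. The normals at a junction span $\R^2$, so the junctions move with the fluid.

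\begin{definition}[Strictly stable equilibrium]\label{def:eq}
A network $\Sigma$ is an equilibrium if $\sigma\kappa=[\pi]$ for a function $\pi$ which is constant in each cell. It is strictly stable if the second variation
\[
\mathcal I(\eta,\xi)=\int_\Sigma\sigma(\eta'\xi'-\kappa^2\eta\xi)\,ds-\sum_Q\sum_i\sigma_i\kappa_i\,(\cc_Q(\eta)\cdot\ta_i)\,(\cc_Q(\xi)\cdot\nn_i)
\]
satisfies $\mathcal I(\eta,\eta)\ge0$ for all flux-free $\eta\in Y^1$, with equality only for normal components of infinitesimal rigid motions.
\end{definition}

The edges of an equilibrium are circular arcs or segments. The form $\mathcal I$ is symmetric because $\sum_i\sigma_i\kappa_i=0$ at each vertex.

\section{Main results}\label{sec:main}

\begin{theorem}[Local well-posedness]\label{thm:wp}
Assume \emph{(\textbf{A1})--(\textbf{A2})}, and let $(\vv_0,\gamma_0)$ be a state of class $\delta_0\in(0,\frac14]$. There are $T>0$ and $\delta_1\in(0,\delta_0)$ such that the following holds.
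\begin{enumerate}
\item There is a solution $(\vv,\gamma)$ of class $\delta_1$ on $[0,T]$ with initial state $(\vv_0,\gamma_0)$.
\item Any two solutions with this initial state, of arbitrary classes, coincide as long as both exist.
\item Suppose that states $(\vv_0^j,\gamma_0^j)$ are bounded in $H^{1+\delta_0}\times H^{3/2+\delta_0}$ and converge to $(\vv_0,\gamma_0)$ in $L^2\times C^1$. For large $j$ the corresponding solutions exist on $[0,T]$. In suitable parametrizations they converge to $(\vv,\gamma)$ in $C([0,T];H^{1+\delta_1}\times H^{3/2+\delta_1})$.
\end{enumerate}
\end{theorem}

No smallness is required, and \eqref{eq4} is the only compatibility condition at the interfaces.

\begin{theorem}[Global existence and convergence to equilibrium]\label{thm:stab}
Assume \emph{(\textbf{A1})--(\textbf{A2})}. Let $\gamma_*$ be a strictly stable equilibrium, parametrized by arclength, and let $\delta_0\in(0,\frac14]$. There are $\varepsilon,\delta_1,c,C>0$ with the following property. Suppose that a state $(\vv_0,\gamma_0)$ satisfies
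\[
\|\vv_0\|_{H^{1+\delta_0}}+\|\gamma_0-\gamma_*\|_{H^{3/2+\delta_0}}\le\varepsilon,
\]
and that its cells have the same areas as those of $\gamma_*$. Then the solution exists for all $t\ge0$. There is an equilibrium $\gamma_\infty$, congruent to $\gamma_*$, such that in a suitable parametrization
\[
\|\vv(t)\|_{H^{1+\delta_1}}+\|\gamma(t)-\gamma_\infty\|_{H^{3/2+\delta_1}}\le Ce^{-ct},\qquad t\ge0 .
\]
\end{theorem}

\begin{remark}
For equal surface tensions the standard double bubble is strictly stable, see \cite{AAG}. Theorem \ref{thm:stab} applies to it for all densities and viscosities.
\end{remark}

\begin{remark}
The exponent $\delta_1$ is not explicit, and in Theorem \ref{thm:wp} it may depend on the initial state. We do not determine the optimal regularity. Triple lines in three dimensions, and the convergence of the diffuse interface model to these solutions, are not treated here.
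\end{remark}

\section{The linearized problem}\label{sec:lin}

Let $b\in H^{1/2+\delta_0}(\Sigma)$ be real-valued and vanish at the vertices. Set
\[
\langle\cA\uu,\psi\rangle=\int_\Omega2\nu_0D\uu:D\psi\,dx,\qquad\cB\uu=a^{-1}\uu\cdot\nn,\qquad K=d^*a^2d .
\]
For $z=(\uu,h)$ define
\[
\sM z=(\rho_0\uu,\,h),\qquad\sL z=(\cA\uu+\cB^*Kh,\ bh'-\cB\uu).
\]
In resolvent problems we complexify all spaces and use sesquilinear pairings. For $|\lambda|\ge1$ and $|\theta|\le\delta_0$ we introduce the Hilbert spaces $X_\lambda^\theta$ and $W_\lambda^\theta$ with norms
\begin{align*}
\|(\uu,h)\|_{X^\theta_\lambda}^2&=\|(|\lambda|+\mathbb A)^{(1+\theta)/2}\uu\|^2+\|(|\lambda|+\Lambda)\Lambda^{1/2+\theta}h\|^2,\\
\|(f,g)\|_{W^\theta_\lambda}^2&=\|(|\lambda|+\mathbb A)^{(-1+\theta)/2}f\|^2+\|\Lambda^{1/2+\theta}g\|^2 .
\end{align*}
These are weighted sequence spaces. So for each $\lambda$ they form complex interpolation scales in $\theta$, with equality of norms.

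\begin{theorem}[Resolvent estimate]\label{thm:res}
There are $\delta\in(0,\delta_0)$, $\omega\ge1$ and $C$ such that, whenever $\re\lambda\ge-1$ and $|\lambda|\ge\omega$, the operator $\lambda\sM+\sL\colon X^\delta_\lambda\to W^\delta_\lambda$ is invertible and its inverse has norm at most $C$.
\end{theorem}

\begin{proof}
\emph{Step 1: boundedness.} Let $|\theta|\le\delta_0$. Since $a\in H^{1/2+\delta_0}(\Sigma)$ equals $1$ at the vertices, $a^{\pm1}$ are multipliers on $Y^{1/2+\theta}$ and $Z^{1/2+\theta}$. Multiplication by $b$ maps $Z^{1/2+\theta}$ to $Y^{1/2+\theta}$. Both facts follow from \eqref{prod} for $\theta=\pm\delta_0$, and by interpolation in between. Together with Lemma \ref{lem:trace} this gives bounded operators
\[
\cB\colon V^{1+\theta}\to Y^{1/2+\theta},\qquad\cB^*K\colon Y^{3/2+\theta}\to V^{-1+\theta},\qquad b\partial_s\colon Y^{3/2+\theta}\to Y^{1/2+\theta}.
\]
Also $\cA\colon V^{1+\theta}\to V^{-1+\theta}$ is bounded, since $\nu_0$ is a multiplier on $H^\theta$. Finally, $\|(\lambda\rho_0\uu,0)\|_{W_\lambda^\theta}\le C|\lambda|^{(1+\theta)/2}\|\uu\|$. Hence $\lambda\sM$ and $\sL$ are bounded from $X_\lambda^\theta$ to $W_\lambda^\theta$, uniformly in $\lambda$.

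\emph{Step 2: two inequalities.} By Lemma \ref{lem:trace}, $\cB\colon V^1\to Y^{1/2}$ has closed range of finite codimension. Therefore
\begin{equation}\label{infsup}
\|g\|_{Y^{-1/2}}\le C(\|\cB^*g\|_{V^{-1}}+\|g\|_{Y^{-1}}).
\end{equation}
The operator $K\colon Y^{3/2}\to Y^{-1/2}$ is Fredholm of index zero, so \eqref{infsup} gives
\begin{equation}\label{ell}
\|h\|_{Y^{3/2}}\le C(\|\cB^*Kh\|_{V^{-1}}+\|h\|_{Y^1}).
\end{equation}
Next let $h\in Y^2$. Since $b$ vanishes at the vertices, integration by parts gives
\[
2\re\langle bh',Kh\rangle=\big\langle a^2b'-b(a^2)',|h'|^2\big\rangle .
\]
The first factor on the right lies in $H^{-1/2+\delta_0}$. The product of two functions in $H^{1/2-\delta_0/4}$ of an interval lies in $H^{1/2-\delta_0}$. By density we get, for all $h\in Y^{3/2}$,
\begin{equation}\label{transp}
|\re\langle bh',Kh\rangle|\le C\|h\|^2_{Y^{3/2-\delta_0/4}}.
\end{equation}

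\emph{Step 3: the estimate for $\theta=0$.} Let $\re\lambda\ge-1$ and
\begin{equation}\label{res}
\lambda\rho_0\uu+\cA\uu+\cB^*Kh=f,\qquad\lambda h+bh'-\cB\uu=g .
\end{equation}
Write $X=\|(\uu,h)\|_{X^0_\lambda}$ and $R=\|(f,g)\|_{W^0_\lambda}$. Note that
\begin{equation}\label{low}
\|\uu\|\le|\lambda|^{-1/2}X,\qquad\|h\|_{Y^{3/2-r}}\le|\lambda|^{-r}X\quad(0\le r\le1).
\end{equation}
Test the first equation with $\uu$ and the second with $Kh$, and add the real parts. The coupling terms cancel. Korn's inequality, \eqref{transp} and \eqref{low} yield
\begin{equation}\label{e1}
\|\uu\|_{V^1}^2\le C(RX+|\lambda|^{-\delta_0/2}X^2).
\end{equation}

To estimate $h$, take $\psi\in V^1$ of norm one. Split $\psi=\psi_1+\psi_2$ according to the spectral subspaces $\mathbb A\le|\lambda|^{3/2}$ and $\mathbb A>|\lambda|^{3/2}$. By Step 1 and \eqref{low},
\[
|\langle\cB^*Kh,\psi_1\rangle|\le C\|h\|_{Y^{3/2-\delta_0}}\|\psi_1\|_{V^{1+\delta_0}}\le C|\lambda|^{-\delta_0/4}X .
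\]
For $\psi_2$ we use the first equation in \eqref{res} and $\|\psi_2\|\le|\lambda|^{-3/4}$:
\[
|\langle\cB^*Kh,\psi_2\rangle|\le C(R+\|\uu\|_{V^1}+|\lambda|^{-1/4}X).
\]
Now \eqref{ell} gives
\begin{equation}\label{e2}
\|h\|_{Y^{3/2}}\le C(R+\|\uu\|_{V^1}+|\lambda|^{-\delta_0/4}X).
\end{equation}
The first equation tested with $\uu$ bounds $|\lambda|\|\uu\|^2$, and the second equation bounds $|\lambda|\|h\|_{Y^{1/2}}$. This gives $X\le C(R+\|\uu\|_{V^1}+\|h\|_{Y^{3/2}})$. Inserting \eqref{e1} and \eqref{e2}, we obtain $X\le CR$ for $|\lambda|\ge\omega$ with $\omega$ large.

\emph{Step 4: invertibility for $\theta=0$.} Step 3 holds uniformly when $b$ is replaced by $tb$, $0\le t\le1$. By the method of continuity it suffices to treat $b=0$. The operator $\sM\colon V^1\times Y^{3/2}\to V^{-1}\times Y^{1/2}$ is compact, and $\cA\colon V^1\to V^{-1}$ is invertible. The Schur complement of $\cA$ in $\sL$ is $\cB\cA^{-1}\cB^*K$. By \eqref{infsup}, $\cB\cA^{-1}\cB^*$ satisfies a G\aa rding inequality on $Y^{-1/2}$, so the Schur complement is Fredholm of index zero. The same is then true of $\lambda\sM+\sL$, which is injective by Step 3.

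\emph{Step 5: extrapolation.} The constants in Steps 1 and 3 do not depend on $\lambda$. Lemma \ref{lem:sn} therefore yields the assertion with one $\delta>0$ for all $\lambda$.
\end{proof}

From now on $\delta$ is the exponent of Theorem \ref{thm:res}, $\beta=\frac{1+\delta}2$ and $p=8/\delta$. We put
\[
E_1=V^{1+\delta}\times Y^{3/2+\delta},\qquad E_*=V^{1+\delta/2}\times Y^{3/2+\delta/2},\qquad E_0=V^{-1+\delta}\times Y^{1/2+\delta},
\]
with norms $\|\cdot\|_1$, $\|\cdot\|_*$ and $\|\cdot\|_0$. With the Bessel potential space $\mathbb K=H^{\beta,p}(\R;L^2(\Omega)^2)$ we define
\[
\mathbb E=\{(\uu,h)\in L^p(\R;E_1):\ \uu\in\mathbb K,\ h\in W^{1,p}(\R;Y^{1/2+\delta})\}.
\]
Let $\mathbb K_T$ and $\mathbb E_T$ consist of the restrictions to $(-\infty,T)$ of elements which vanish for $t<0$. They carry the quotient norms. In the next two statements the constants are uniform for $T$ in any bounded interval $(0,T_0]$.

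\begin{theorem}[Maximal regularity]\label{thm:mr}
For $f\in L^p(0,T;E_0)$ and $k\in\mathbb K_T$, the equation
\[
\partial_t\sM z+\sL z=f+(\partial_tk,0)
\]
has a unique solution $z\in\mathbb E_T$, and $\|z\|_{\mathbb E_T}\le C(\|f\|_{L^p(0,T;E_0)}+\|k\|_{\mathbb K_T})$.
\end{theorem}

\begin{proof}
Extend the data to functions supported in $[0,T_0+1]$. By Theorem \ref{thm:res}, the solution $\hat z=(\hat\uu,\hat h)$ of $(\lambda\sM+\sL)\hat z=\hat f+(\lambda\hat k,0)$ satisfies
\[
\|\hat z\|_1+|\lambda|^\beta\|\hat\uu\|+|\lambda|\|\hat h\|_{Y^{1/2+\delta}}\le C(\|\hat f\|_0+|\lambda|^\beta\|\hat k\|),\qquad\re\lambda\ge\omega .
\]
The operator $\lambda\partial_\lambda(\lambda\sM+\sL)^{-1}=-(\lambda\sM+\sL)^{-1}\lambda\sM(\lambda\sM+\sL)^{-1}$ obeys the same bound. Mikhlin's theorem for operator-valued symbols between Hilbert spaces \cite{HNVW}, applied on $\re\lambda=\omega$, gives a solution together with the estimate for $e^{-\omega t}z$ in $\mathbb E$.

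The resolvent is holomorphic and bounded in $\re\lambda\ge\omega$. By the Paley--Wiener theorem, a solution vanishes for $t<t_0$ if the right-hand side does. With $t_0=0$ this shows $z\in\mathbb E_T$. With $t_0=T$, applied to a compactly supported extension of a solution of the homogeneous problem, it shows uniqueness.
\end{proof}

\begin{lemma}\label{lem:time}
For $z=(\uu,h)\in\mathbb E_T$, matrix fields $H$ and vector fields $f$ we have
\begin{align}
\sup_{t\le T}\|z(t)\|_*&\le C\|z\|_{\mathbb E_T},\label{t1}\\
\|H\uu\|_{\mathbb K_T}&\le C\big(\|H\|_{L^\infty(\Omega\times(0,T))}+\|\partial_tH\|_{L^p(0,T;L^2)}\big)\|z\|_{\mathbb E_T},\label{t2}\\
\Big\|\int_0^tf\,dt'\Big\|_{\mathbb K_T}&\le CT^{1-\beta}\|f\|_{L^p(0,T;L^2)}.\label{t3}
\end{align}
Moreover, $z$ is continuous with values in $E_*$.
\end{lemma}

\begin{proof}
Mikhlin's theorem gives $\uu\in H^{\delta/4,p}(\R;V^{1+\delta/2})$ and $h\in H^{\delta/2,p}(\R;Y^{3/2+\delta/2})$ for elements of $\mathbb E$. As $\delta/4>1/p$, continuity and \eqref{t1} follow.

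Extend $H$ constantly in time outside $[0,T]$. Multiplication by $H$ maps $L^p(\R;V^0)$ to $L^p(\R;L^2)$. It maps $W^{1,p}(\R;V^0)\cap L^p(\R;V^2)$, which embeds in $L^\infty(\Omega\times\R)$, to $W^{1,p}(\R;L^2)$. The operator $(1-\partial_t^2)^{1/2}+\mathbb A$ has bounded imaginary powers, again by Mikhlin's theorem. So the complex interpolation space of order $\beta$ between the two domains is $H^{\beta,p}(\R;V^0)\cap L^p(\R;V^{1+\delta})$. This proves \eqref{t2}.

For \eqref{t3}, reflect the integral evenly at $T$, extend it by zero, and interpolate between $L^p$ and $W^{1,p}$.
\end{proof}

\section{Proof of Theorem \ref{thm:wp}}\label{sec:wp}

We take the initial network as $\Sigma$. For continuous vector fields $\ww$ let
\[
B(\ww)=\Big(\ww-\sum_Q\chi_Q\ww(Q)\Big)\cdot\ee\quad\text{on }\Sigma .
\]
This function vanishes at the vertices. We apply Section \ref{sec:lin} with $b=B(\vv_0)/a$.

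\subsection{Transformation to the initial configuration}
Let $\bar\vv$ be a finite sum of eigenfunctions of $\mathbb A$, to be chosen close to $\vv_0$. For $z=(\uu,h)$ with $\|\nabla\cE h\|_{L^\infty}\le\frac14$ put
\[
\Phi=\mathrm{id}+\cE h,\qquad F=\nabla\Phi,\qquad J=\det F,\qquad P=F/J,\qquad G=F^TF/J .
\]
Then $\Phi$ is a diffeomorphism of $\overline\Omega$ extending $\gamma_h$. We represent the velocity as
\begin{equation}\label{rep}
\vv\circ\Phi=\ww:=\bar\vv\circ\Phi+P\uu .
\end{equation}
The Piola transform $\psi\mapsto(P\psi)\circ\Phi^{-1}$ and its inverse preserve solenoidality, and $P\psi\cdot\gamma_h'^\perp=\psi\cdot\nn$ on $\Sigma$. Edge by edge, the curvature and the slope of $\gamma_h$ are
\[
\kappa(h)=\frac{\gamma_h''\cdot\gamma_h'^\perp}{|\gamma_h'|^3},\qquad q(h)=\frac{\gamma_h'\cdot\mm}{\gamma_h'\cdot\ee}.
\]
Define $\cN=(\cN_1,\cN_2)$ and, for time-dependent $z$, the vector field $\mathbf f(z)$ by
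\begin{align*}
\langle\cN_1(z),\psi\rangle&=\int_\Omega2\nu_0J\operatorname{sym}(\nabla\ww F^{-1}):\big(\nabla(P\psi)F^{-1}\big)\,dx-\langle\kappa(h),\psi\cdot\nn\rangle,\\
\cN_2(z)&=q(h)B(\ww)-\ww\cdot\mm,\\
\mathbf f(z)&=\rho_0\Big(\partial_tF^T\ww-F^T\nabla\ww F^{-1}(\ww-\partial_t\Phi)-\partial_t\big(F^T(\bar\vv\circ\Phi)\big)\Big).
\end{align*}
For $0<\delta'\le\delta_0$, \eqref{prod} shows that $\cN$ maps $V^{1+\delta'}\times Y^{3/2+\delta'}$ to $V^{-1+\delta'}\times Y^{1/2+\delta'}$ and is bounded on bounded sets. The vertex condition holds because $\cN_2(z)_i(Q)=-\ww(Q)\cdot\nn_i(Q)$.

\begin{lemma}\label{lem:equiv}
Let $\uu\in L^\infty(0,T;V^{1+\delta'})\cap C([0,T];V^0)$ and $h\in L^\infty(0,T;Y^{3/2+\delta'})\cap W^{1,\infty}(0,T;Y^{1/2+\delta'})$, with $\|\nabla\cE h\|_{L^\infty}\le\frac14$. Then $(\vv,\gamma_h)$ is a solution of class $\delta'$ if and only if
\begin{equation}\label{sys}
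\partial_t(\rho_0G\uu)+\cN_1(z)=\mathbf f(z),\qquad\partial_th+\cN_2(z)=0 .
\end{equation}
\end{lemma}

\begin{proof}
After division by $\gamma_h'\cdot\ee$, the kinematic condition $(\zeta(\partial_th)-\ww)\cdot\gamma_h'^\perp=0$ reads
\[
\partial_th=\ww\cdot\mm-q(h)\Big(\ww-\sum_Q\chi_Q\cc_Q(\partial_th)\Big)\cdot\ee .
\]
Both this condition and the second equation of \eqref{sys} imply $\cc_Q(\partial_th)=\ww(Q)$. Hence they are equivalent. We assume them from now on.

By \eqref{eq4}, integration by parts in the last term of \eqref{weak} produces no vertex terms. That term becomes the time integral of $-\langle\kappa(h),(\phi\circ\gamma_h)\cdot\gamma_h'^\perp\rangle$. By mollification, both \eqref{weak} in this form and the first equation of \eqref{sys} extend to bounded solenoidal test fields in $H^1(\Omega\times(0,T))$ with compact support. The substitution $\phi\circ\Phi=P\psi$ is a bijection of this class, since $\Phi$ is Lipschitz in space and time and $P^{\pm1}\in H^1\cap L^\infty$. It turns the viscous and capillary terms into $\langle\cN_1(z),\psi\rangle$.

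With $\mathbf y=F^{-1}(\ww-\partial_t\Phi)$, the inertial term becomes
\[
-\iint\rho_0J\ww\cdot\big(\partial_t(P\psi)+\nabla(P\psi)\mathbf y\big)\,dx\,dt .
\]
We have $\dv(J\mathbf y)=-\partial_tJ$, and $\mathbf y\cdot\nn=0$ on $\Sigma$ by the kinematic condition. Integrating by parts in each cell, we find that this equals
\[
\iint\rho_0\Big(-F^T\ww\cdot\partial_t\psi+(F^T\nabla\ww\,\mathbf y-\partial_tF^T\ww)\cdot\psi\Big)dx\,dt .
\]
Since $F^T\ww=G\uu+F^T(\bar\vv\circ\Phi)$, the claim follows.
\end{proof}

\subsection{The nonlinear estimate}
Below, constants $\bar C$ may depend on $\bar\vv$, whereas constants $C$ do not.

\begin{lemma}\label{lem:nl}
Let $r>0$ be small and $\|\bar\vv-\vv_0\|_{V^{1+\delta}}\le r$. Then $\cN$ is smooth from $\{z\in E_1:\|z\|_*<r\}$ to $E_0$, and on this set
\begin{equation}\label{nl}
\|\cN'(z)\dot z-\sL\dot z\|_0\le Cr^\delta\|\dot z\|_1+\bar C(1+\|z\|_1)\|\dot z\|_* .
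\end{equation}
\end{lemma}

\begin{proof}
Smoothness follows from the rules of Section \ref{sec:frame}. A dot denotes the derivative in the direction $\dot z=(\dot\uu,\dot h)$. We write $\simeq$ for equality up to terms bounded by the right-hand side of \eqref{nl}.

By Lemma \ref{lem:ext}, $\|F-I\|_{H^{1+\delta/2}}\le Cr$ and $\|\dot F\|_{H^{1+\delta/2}}\le C\|\dot z\|_*$. The same bounds hold for $P$. Moreover, $\|P\|_{H^{1+\delta}}\le C(1+\|z\|_1)$ and $\|\dot P\|_{H^{1+\delta}}\le C(\|\dot z\|_1+\|z\|_1\|\dot z\|_*)$. We apply \eqref{tame} to
\[
\dot\ww=P\dot\uu+\dot P\uu+(\nabla\bar\vv\circ\Phi)\cE\dot h
\]
and use $\|\uu\|_{L^\infty}\le Cr$. This gives
\begin{equation}\label{w}
\dot\ww\simeq\dot\uu\ \text{ in }H^{1+\delta},\qquad\|\dot\ww\|_{L^\infty}\le\bar C\|\dot z\|_*,\qquad\|\ww\|_{H^{1+\delta}}\le\bar C(1+\|z\|_1).
\end{equation}
Since $\vv_0\in C^{0,\delta}$, we also have $\|\ww-\vv_0\|_{L^\infty}\le Cr^\delta$.

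\emph{Viscous term.} By \eqref{prod}, $H^{1+\delta/2}(\Omega)$ multiplies both $H^\delta$ and $H^{1-\delta}$. A derivative falling on $F$, $J$ or $P$ therefore contributes at most $C\|\dot z\|_*\|\ww\|_{H^{1+\delta}}$ in $V^{-1+\delta}$. In the remaining term, replacing $F$ by $I$ costs $Cr\|\dot\ww\|_{H^{1+\delta}}$. By \eqref{w}, the derivative of the viscous term is $\simeq\cA\dot\uu$.

\emph{Capillary term.} The space $H^{1/2+\delta/2}(\Sigma)$ multiplies $H^{-1/2+\delta}(\Sigma)=Y^{-1/2+\delta}$. In the former space, $\gamma_h'^\perp/|\gamma_h'|^3$ differs from $\nn$ by at most $Cr$, and its derivative in the direction $\dot z$ is bounded by $C\|\dot z\|_*$. Thus \eqref{gprime} gives $\dot\kappa\simeq a\dot h''$ in $Y^{-1/2+\delta}$. Also $K\dot h=-a^2\dot h''-(a^2)'\dot h'\simeq-a^2\dot h''$. So the derivative of the capillary term is $\simeq\cB^*K\dot h$.

\emph{Kinematic term.} Here we work in $H^{1/2+\delta}(\Sigma)$. By \eqref{gprime} and \eqref{tame}, $\dot q\simeq\dot h'/a$ and $\|\dot q\|_{L^\infty}\le C\|\dot z\|_*$. Since $\|B(\ww)-B(\vv_0)\|_{L^\infty}\le Cr^\delta$, another use of \eqref{tame} gives $\dot qB(\ww)\simeq b\dot h'$. By \eqref{w}, the point values $\dot\ww(Q)$ are of lower order, and
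\[
q(h)B(\dot\ww)-\dot\ww\cdot\mm\simeq\dot\uu\cdot(q(0)\ee-\mm)=-\cB\dot\uu .\qedhere
\]
\end{proof}

\subsection{Existence and continuous dependence}\label{sec:ex}
Let $\|\bar\vv-\vv_0\|_{V^{1+\delta}}\le r$, and consider any initial value $z_0=(\uu_0,h_0)$ with $\|z_0\|_1\le2r$. The given state corresponds to $z_0=(\vv_0-\bar\vv,0)$. For $z=z_0+\tilde z$ with $\tilde z=(\tilde\uu,\tilde h)\in\mathbb E_T$, system \eqref{sys} becomes
\begin{equation}\label{fp}
\partial_t\sM\tilde z+\sL\tilde z=\big(\sL\tilde z-\cN(z)\big)+(\partial_tk,0),\qquad
k=-\rho_0(G-I)\tilde\uu+\int_0^t\big(\mathbf f(z)-\rho_0\partial_tG\,\uu_0\big)\,dt' .
\end{equation}
Let $\mathcal T\tilde z$ be the solution given by Theorem \ref{thm:mr} for this right-hand side. We consider $\mathcal T$ on the ball $\|\tilde z\|_{\mathbb E_T}\le r'$, where $r'\le r$ and $T\le1$.

On this ball, $\sup_t\|z\|_*\le Cr$ by \eqref{t1}, and $\|z\|_{L^p(0,T;E_1)}\le C(r'+T^{1/p})$. By Lemma \ref{lem:nl}, the map $\tilde z\mapsto\sL\tilde z-\cN(z)$ is Lipschitz into $L^p(0,T;E_0)$ with constant
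\begin{equation}\label{lip}
Cr^\delta+\bar C(r'+T^{1/p}).
\end{equation}
The quantities
\[
\partial_tF,\ \partial_tG\in L^p(L^2),\qquad\partial_t\Phi\in L^p(L^\infty),\qquad\nabla\ww\in L^\infty(L^2),\qquad\ww,\ F^{\pm1},\ G\in L^\infty(L^\infty)
\]
are bounded and Lipschitz functions of $\tilde z$. For $G$ the constants do not involve $\bar\vv$. By \eqref{t2}, the first term of $k$ has Lipschitz constant $Cr$ in $\mathbb K_T$. By \eqref{t3}, the second has Lipschitz constant $\bar CT^{1-\beta}$. So $\mathcal T$ has a Lipschitz constant of the form \eqref{lip}. Moreover, $\|\mathcal T0\|_{\mathbb E_T}\le\bar CT^{1/p}$.

We choose first $r$, then $\bar\vv$, then $r'$ and finally $T$. Then $\mathcal T$ is a contraction of the ball, and it remains so for all smaller $T$. Its fixed point gives $z\in C([0,T];E_*)$, and $\partial_th=-\cN_2(z)\in L^\infty(0,T;Y^{1/2+\delta/2})$. Lemma \ref{lem:equiv} yields a solution of class $\delta/2$. This proves (1).

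The same estimates show that $\mathcal T$, and hence its fixed point, depends on $z_0\in E_1$ in a Lipschitz way. By Lemma \ref{lem:rep} and \eqref{rep}, the states in (3) correspond to values $z_0^j$ which are bounded in $V^{1+\delta_0}\times Y^{3/2+\delta_0}$ and converge to $(\vv_0-\bar\vv,0)$ in $L^2\times C^1$. Since $\delta<\delta_0$, they converge in $E_1$. Thus $z^j\to z$ in $C([0,T];E_*)$. The velocities $\vv^j$ then converge uniformly and are bounded in $H^{1+\delta/2}$. Interpolation gives (3) with $\delta_1=\delta/4$.

\subsection{Uniqueness}
Consider two solutions with the same initial state, and decrease $\delta_0$ so that both are of class $\delta_0$. The set of times at which they agree is closed. Any of their states can serve as initial state. It is therefore enough to prove that they agree for small $t>0$. For this we show that each of them lies in the contraction ball when $T$ is small.

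By Lemma \ref{lem:rep}, \eqref{rep} and Lemma \ref{lem:equiv}, each solution gives, for small $T$, a solution $z$ of \eqref{sys}. It has the regularity of Lemma \ref{lem:equiv} with $\delta'=\delta_0$, and $z(0)=z_0=(\vv_0-\bar\vv,0)$. Only the time regularity of $\uu$ is missing. By \eqref{sys}, $\partial_t(\rho_0G\uu)\in L^\infty(0,T;V^{-1+\delta_0})$. Also $\partial_tG\in L^\infty(0,T;L^2)$, and $\uu$ is bounded. For $\mathbf d=\uu(t_2)-\uu(t_1)$ we deduce
\begin{align*}
c\|\mathbf d\|^2&\le\big\langle(\rho_0G\uu)(t_2)-(\rho_0G\uu)(t_1),\mathbf d\big\rangle-\big\langle\rho_0(G(t_2)-G(t_1))\uu(t_1),\mathbf d\big\rangle\\
&\le C|t_2-t_1|\,\|\mathbf d\|_{V^{1-\delta_0}}\le C|t_2-t_1|\,\|\mathbf d\|^{2\delta_0/(1+\delta_0)} .
\end{align*}
Hence $\uu$ is H\"older continuous in $V^0$ with exponent $\frac{1+\delta_0}2>\beta$. Reflecting $z-z_0$ evenly at $T$ and extending it by zero, we see that $z-z_0\in\mathbb E_T$ and that $\|z-z_0\|_{\mathbb E_T}\to0$ as $T\to0$. So for small $T$ it is the fixed point of $\mathcal T$. This proves (2).\qed

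\section{Proof of Theorem \ref{thm:stab}}\label{sec:stab}

We use the construction of Section \ref{sec:wp} for the reference state $(0,\gamma_*)$, with $\bar\vv=0$ and $b=0$. Now $\Sigma$ is edgewise smooth and $\cN(0)=0$. Put $\sL_*=\cN'(0)$.

\subsection{Decay of the linearized flow}
Letting $r\to0$ in Lemma \ref{lem:nl} shows that $\sL_*-\sL$ is bounded from $E_*$ to $E_0$. Since $\|z\|_*\le C|\lambda|^{-\delta/4}\|z\|_{X_\lambda^\delta}$, Theorem \ref{thm:res} holds for $\sL_*$ with a larger $\omega$. Hence so does Theorem \ref{thm:mr}. As $\sM\colon E_1\to E_0$ is compact, $(\lambda\sM+\sL_*)^{-1}$ is meromorphic in $\mathbb C$ by the analytic Fredholm theorem.

We use the normal displacement $\eta=\zeta(h)\cdot\nn$. It has the same vertex values as $h$, so $h\mapsto\eta$ is an automorphism of $Y^{1/2+\delta}$. This map sends $\cN_2'(0)z$ to $-\uu\cdot\nn$. The linearization of $\kappa(h)$ is $\eta''+\kappa^2\eta$. At a vertex,
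\[
\eta_i'+\kappa_i\,\cc_Q(\eta)\cdot\ta_i=\zeta(h)_i'\cdot\nn_i=h'(Q),
\]
which does not depend on $i$. Integrating by parts, we obtain
\begin{equation}\label{linform}
\langle\cN_1'(0)z,\psi\rangle=\langle\cA\uu,\psi\rangle+\mathcal I(\eta,\psi\cdot\nn)\qquad\text{for }\psi\in V^1\text{ with }\psi\cdot\nn\in Y^1 .
\end{equation}
Let $\mathcal R$ be the space of all $(0,h)$ for which $\eta$ is the normal component of an infinitesimal rigid motion. We call $z$ flux-free if $\eta$ is.

\begin{lemma}\label{lem:decay}
There are $\omega_0,C>0$ such that, for each flux-free $y_0\in E_1$, the solution of $\partial_t\sM y+\sL_*y=0$, $y(0)=y_0$, satisfies
\[
\|y_\infty\|_1+\|e^{\omega_0t}(y-y_\infty)\|_{L^p(0,\infty;E_1)}\le C\|y_0\|_1\qquad\text{for some }y_\infty\in\mathcal R .
\]
\end{lemma}

\begin{proof}
Let $(\lambda\sM+\sL_*)z=0$ with $\re\lambda\ge0$ and $\lambda\ne0$. Then $\lambda\eta=\uu\cdot\nn$, so $\eta$ is flux-free, and \eqref{linform} gives
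\[
\re\lambda\,\big(\|\sqrt{\rho_0}\uu\|^2+\mathcal I(\eta,\eta)\big)+\langle\cA\uu,\uu\rangle=0 .
\]
Hence $z=0$. The resolvent has only finitely many poles in $\re\lambda\ge-1$. So for some $\omega_0\in(0,1)$, the only possible pole in $\re\lambda\ge-\omega_0$ is $0$.

Write $\hat y(\lambda)=(\lambda\sM+\sL_*)^{-1}\sM y_0=\lambda^{-m}(z_1+\lambda z_2+\cdots)$ near $0$, with $z_1\ne0$. The second equation shows that $\hat y(\lambda)$ is flux-free, and hence so is each $z_j$.

If $m\ge1$, then $\sL_*z_1=0$. Thus $\uu_1\cdot\nn=0$, and \eqref{linform} with $\psi=\uu_1$ gives $\uu_1=0$. By Lemma \ref{lem:trace} we may next choose $\psi\cdot\nn=\eta_1$. This gives $\mathcal I(\eta_1,\eta_1)=0$, so $z_1\in\mathcal R$.

If $m\ge2$, then also $\sL_*z_2=-\sM z_1$. Thus $\uu_2\cdot\nn=\eta_1$ and $\langle\cA\uu_2,\uu_2\rangle=-\mathcal I(\eta_2,\eta_1)$. The right-hand side vanishes by the Cauchy--Schwarz inequality for $\mathcal I$. Hence $\uu_2=0$ and $z_1=0$, a contradiction.

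So $m\le1$, and the residue $y_\infty$ lies in $\mathcal R\cap\ker\sL_*$. Put $y_1=y_0-y_\infty$. The Laplace transform of $y-y_\infty-e^{-t}y_1$ is
\[
\hat y(\lambda)-\frac{y_\infty}\lambda-\frac{y_1}{\lambda+1}=(\lambda\sM+\sL_*)^{-1}\frac{(\sM-\sL_*)y_1}{\lambda+1}.
\]
It is holomorphic in $\re\lambda\ge-\omega_0$ and of order $|\lambda|^{-1}$ in $E_1$ at infinity. We may therefore invert it on the line $\re\lambda=-\omega_0$, where Mikhlin's theorem gives the estimate.
\end{proof}

\subsection{The nonlinear iteration}
By Lemma \ref{lem:rep}, small rigid motions of $\Sigma$ are represented by a smooth map $\xi\mapsto\Xi(\xi)\in E_1$, defined near $0\in\R^3$. It satisfies $\Xi(0)=0$ and $\cN(\Xi(\xi))=0$, and the range of $\Xi'(0)$ is $\mathcal R$.

We differentiate once more in the proof of Lemma \ref{lem:nl}. By \eqref{prod} and \eqref{tame}, at most one factor in each product has to be estimated in $E_1$. For small $\|z\|_*$ this gives
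\begin{equation}\label{quad}
\|\cN'(z)\dot z-\sL_*\dot z\|_0\le C(\|z\|_*\|\dot z\|_1+\|z\|_1\|\dot z\|_*).
\end{equation}
Since $\bar\vv=0$, every term of $k$ in \eqref{fp} is at least quadratic in $(z_0,\tilde z)$.

Fix $T\ge2$ and consider \eqref{fp} with $\sL_*$ in place of $\sL$. Its right-hand side is $-\sL_*z_0$ plus a remainder. By \eqref{quad} and Lemma \ref{lem:time}, the remainder has Lipschitz constant $C_Tr$ on a ball of small radius $r$ in $E_1\times\mathbb E_T$. Hence, if $\|z_0\|_1,|\xi|\le r$ with $r$ small depending on $T$, the solution $z$ exists on $[0,T]$. We subtract the stationary solution $\Xi(\xi)$ and put $D=\|z_0-\Xi(\xi)\|_1$. Then
\begin{equation}\label{approx}
\sup_{t\le T}\|z(t)-\Xi(\xi)\|_*\le C_TD,\qquad\|z-\Xi(\xi)-y\|_{L^p(0,T;E_1)}\le C_TrD,
\end{equation}
where $y$ solves the linearized equation with initial value $z_0-\Xi(\xi)$.

The cell areas are quadratic polynomials in $h$, and their derivatives at $0$ are the fluxes of $\eta$. Suppose that $z_0$ has the same areas as $\Sigma$, and hence as $\Xi(\xi)$. Then $z_0-\Xi(\xi)$ differs from a flux-free element by at most $CrD$ in $E_1$. So \eqref{approx} also holds with a flux-free $y$, and Lemma \ref{lem:decay} applies to it.

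Choose $\xi'$ with $\Xi'(0)(\xi'-\xi)=y_\infty$ and $|\xi'-\xi|\le CD$. Then $\|\Xi(\xi')-\Xi(\xi)-y_\infty\|_1\le CrD$. Consequently there is $t_1\in(T-1,T)$ with
\[
\|z(t_1)-\Xi(\xi')\|_1\le(Ce^{-\omega_0T}+C_Tr)D\le\tfrac12D,
\]
if first $T$ is chosen large and then $r$ small.

For the data of the theorem, $\|z_0\|_1\to0$ as $\varepsilon\to0$ by Lemma \ref{lem:rep}. The areas are conserved by \eqref{eq3} and $\dv\vv=0$. Starting from $\xi_0=0$, we can therefore iterate. We obtain times $t_j$ with $T-1<t_{j+1}-t_j<T$, and parameters $\xi_j$, such that
\[
\|z(t_j)-\Xi(\xi_j)\|_1\le2^{-j}\|z_0\|_1,\qquad|\xi_{j+1}-\xi_j|\le C2^{-j}\|z_0\|_1 .
\]
For small $\varepsilon$ the conditions $\|z(t_j)\|_1,|\xi_j|\le r$ hold at every step. The solution is thus global, and $\xi_j$ converges to some $\xi_\infty$. By \eqref{approx}, $z(t)\to\Xi(\xi_\infty)$ exponentially in $E_*$. This is the assertion with $\delta_1=\delta/2$.\qed

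\section{Appendix}

\subsection{\v{S}ne\u{\i}berg's theorem}
We have used the following quantitative version of \cite{Sn}. A proof is given in \cite[Appendix A]{ABES}.

\begin{lemma}\label{lem:sn}
Let $(X_0,X_1)$ and $(W_0,W_1)$ be interpolation couples of Banach spaces, and let $S\colon X_j\to W_j$ be linear with norm at most $M$ for $j=0,1$. Suppose that $S\colon[X_0,X_1]_{1/2}\to[W_0,W_1]_{1/2}$ is invertible and that its inverse has norm at most $M$. Then there are $\epsilon,C>0$, depending only on $M$, such that for $|\vartheta-\frac12|\le\epsilon$ the operator $S\colon[X_0,X_1]_\vartheta\to[W_0,W_1]_\vartheta$ is invertible and its inverse has norm at most $C$.
\end{lemma}

\subsection{A singular mode at the junction}\label{sec:sing}
The following linear computation is not used in the proofs. It explains why we work at low regularity. Let $\sigma=\nu=1$ and, in polar coordinates $(r,\vartheta)$, consider the three rays $\vartheta=\vartheta_j=2\pi j/3$. For $0<\mu<1$ put
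\[
g_\mu(\vartheta)=\sum_{k\in1+3\mathbb Z}\frac{\cos k\vartheta}{(k^2-(\mu+1)^2)(k^2-(\mu-1)^2)} .
\]
Then $g_\mu(\vartheta_j)=g_\mu(0)\cos\vartheta_j$, and
\[
\Delta^2(r^{\mu+1}g_\mu)=\frac{2\pi}3r^{\mu-3}\sum_j\cos\vartheta_j\,\delta_{\vartheta_j}\qquad\text{for }r>0 .
\]
The term $k=1$ makes $g_\mu(0)\to-\infty$ as $\mu\to0$, and the term $k=-2$ makes $g_\mu(0)\to+\infty$ as $\mu\to1$. So $g_\mu(0)=0$ for some $\mu\in(0,1)$; numerically, $\mu\approx0.84$.

For this $\mu$, the field $\uu=\nabla^\perp(r^{\mu+1}g_\mu)$ is tangent to the rays. It solves the Stokes equations with the normal forces $h_j''$, where $h_j=c\,r^{\mu+1}\cos\vartheta_j$ for a suitable $c\ne0$. These heights satisfy the vertex conditions. Thus the stationary linearized problem has a solution of locally finite energy whose velocity gradient and curvature are of size $r^{\mu-1}$.

\end{document}
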